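\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{Diameters of random Cayley graphs of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a finite group $G$ and an integer $k\ge2$ we attach a number $D_k(G)$, defined by the cohomology of the integral representations of $G$. For every soluble group $G$, we prove that the Cayley graph of a random generating $k$-tuple has diameter $D_k(G)$ up to a factor $\exp(O((\log\log|G|)^2))$. For arbitrary finite groups with fewer than $k$ generators, $k$ being fixed, we prove that the diameter is $D_k(G)|G|^{o(1)}$. When this is a power of $|G|$, we describe the limiting distributions of the rescaled graphs in terms of spaces of lattices over division algebras. This extends a theorem of El-Baz and Pagano on nilpotent groups of bounded rank and class. The main step is deterministic: a soluble group has large diameter only if it acts on a flat torus, with no global fixed point and with small displacement.
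\end{abstract}

\maketitle

\section{Introduction}

The diameter of a Cayley graph measures how efficiently a set generates a group, and it depends strongly on the group. For non-abelian finite simple groups, Babai's conjecture \cite{BS} predicts a bound which is polylogarithmic in the order. For abelian groups with boundedly many generators, the diameter is a power of the order.

With random generators the abelian case is well understood. Amir and Gurel-Gurevich \cite{AGG} showed that $k$ random elements of $\Z/q\Z$ give a diameter of order $q^{1/k}$. Marklof and Str\"ombergsson \cite{MS}, and then Shapira and Zuck \cite{SZ}, found the limiting distribution, which is that of the $\ell^1$ covering radius of a random lattice in $\R^k$. El-Baz and Pagano \cite{EP} proved that the same law holds for nilpotent groups of bounded rank and class, at the scale $|G^\ab|^{1/k}$. Much of the later work concerns a growing number of generators \cite{HH,HOT,HR,Zhu}.

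In general the abelianisation gives the wrong answer, even for nilpotent groups. A dihedral $2$-group has an abelianisation of order $4$, yet its diameter is $\gg_k|G|^{1/(k-1)}$. Two theorems on arbitrary generating sets restrict what can happen. Breuillard and Tointon \cite{BT} showed that a diameter of at least $|G|^\eps$ is explained by a virtually abelian quotient. Eberhard, Maini, Sabatini and Tracey \cite{EMST} recently showed, among other things, that a soluble group of exponent $e$ has diameter at most $e(\log|G|)^{O(1)}$. Neither theorem says what the diameter is for random generators. In this article we identify the invariant that determines it.

A \emph{$G$-lattice} is a non-zero free abelian group $\Lambda$ of finite rank on which $G$ acts linearly. Put $\Lambda_\R=\Lambda\otimes\R$ and $T_\Lambda=\Lambda_\R/\Lambda$. The finite group $H^1(G,T_\Lambda)\simeq H^2(G,\Lambda)$ classifies the affine actions of $G$ on the torus $T_\Lambda$ with the given linear part. For $k\ge2$ we define
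\begin{equation}\label{eq:D}
D_k(G)=\sup_\Lambda|H^1(G,T_\Lambda)|^{1/\rho(\Lambda)},\qquad \rho(\Lambda)=(k-1)\rk\Lambda+\rk\Lambda^G .
\end{equation}
The trivial lattice $\Z$ contributes $|G^\ab|^{1/k}$. More generally, by Shapiro's lemma, $\Z[G/H]$ contributes $|H^\ab|^{1/((k-1)[G:H]+1)}$.

For a generating tuple $S=(s_1,\dots,s_k)$, we write $\Gamma(G,S)$ for the undirected Cayley graph and $\diam(G,S)$ for its diameter. A \emph{random generating $k$-tuple} is uniform among all generating $k$-tuples. Throughout, $G$ is non-trivial and
\[
L=2+\log_2|G|.
\]

\begin{thm}\label{thm:soluble}
There is an absolute constant $C$ with the following property. Let $k\ge2$, let $G$ be a finite soluble group that can be generated by $k$ elements, and let $S$ be a random generating $k$-tuple. With probability at least $1-1/L$,
\[
\tfrac1{120}D_k(G)\le\diam(G,S)\le L^{C\log L}D_k(G).
\]
The lower bound holds for every finite group and every generating $k$-tuple.
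\end{thm}

There is no assumption on the rank, the derived length or the exponent. When the diameter is a power of $|G|$, we can remove both solubility and the factor $L^{C\log L}$.

\begin{thm}\label{thm:all}
Fix $k\ge2$. Let $G_n$ be finite groups, each generated by fewer than $k$ elements, with $|G_n|\to\infty$. Let $S$ be a random generating $k$-tuple of $G_n$. Then
\[
\frac{\log\diam(G_n,S)-\log D_k(G_n)}{\log|G_n|}\longrightarrow0
\]
in probability. Suppose moreover that $D_k(G_n)\ge|G_n|^\eps$ for a fixed $\eps>0$. Then, along a subsequence, $\diam(G_n,S)/D_k(G_n)$ converges in distribution to the covering radius of a random lattice, whose law is a mixture of Haar measures on arithmetic homogeneous spaces.
\end{thm}

Theorem \ref{thm:limit} is a more precise version, which gives the scaling limit of the whole graph. That such limits are tori is due to Benjamini, Finucane and Tessera \cite{BFT}; we determine the scale and the distribution. For example, let $m\ge2$ and $k\ge3$ be fixed and let $\Z/m\Z$ act faithfully on $\Z/p\Z$. The semidirect product then has random diameter of order $p^{1/((k-1)\varphi(m))}$, and the limit is governed by random modules of rank $k-1$ over $\Z[e^{2\pi i/m}]$.

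Theorem \ref{thm:soluble} rests on a characterisation of large diameter that is valid for every generating set.

\begin{thm}\label{thm:torus}
There is an absolute constant $C$ such that the following holds with $E=L^{C\log L}$. Let $S$ generate a finite soluble group $G$, and suppose that $\gamma=\diam(G,S)>2E$. Then $G$ acts isometrically, with no global fixed point, on a flat torus of dimension at most $L$ and systole at least $1$, in such a way that some point is moved by at most $E/\gamma$ by every element of $S$. Conversely, such an action with displacement at most $\delta$ forces $\gamma\ge1/(3\delta)$.
\end{thm}

For soluble groups, this gives a structure theorem in the spirit of \cite{BT} that reaches from polynomial down to quasi-polylogarithmic diameters.

We prove Theorem \ref{thm:torus} in Section \ref{sec:det}. We find a layer of the derived series at which the diameter jumps, and a character of that layer which is almost trivial on short words. This character lifts to a real-valued homomorphism on a subgroup of the free group, and the conjugates of the lift span a space of logarithmic dimension. That space produces the torus. Clifford theory allows us to take the torus from a list short enough for a first moment argument, which is carried out in Section \ref{sec:random}. Section \ref{sec:limit} combines \cite{BT} with homogeneous dynamics, following the strategy of \cite{MS,SZ,EP}. The last section lists some questions.

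\section{Diameters and actions on tori}\label{sec:det}

In this section and the next, implied constants are absolute. Let $F$ be the free group of rank $k$, mapped onto $G$ by $S$, and let $|\cdot|$ denote word length. A cocycle is a map $b$ satisfying $b(gh)=b(g)+gb(h)$; the associated affine action is $x\mapsto gx+b(g)$. Given a $G$-invariant norm on $\Lambda_\R$, we also write $\|\cdot\|$ for the distance to $0$ in $T_\Lambda$, and $\lambda_1(\Lambda)$ for the least norm of a non-zero vector of $\Lambda$. Every cocycle satisfies $\|b(g)\|\le|g|\max_i\|b(s_i)\|$.

\subsection{The lower bound}

Here $G$ is any finite group.

\begin{lemma}\label{lem:lift}
Let $b\colon G\to T_\Lambda$ be a cocycle that is not a coboundary. If $\|b(s_i)\|\le\delta$ for all $i$, then $\diam(G,S)\ge\lambda_1(\Lambda)/(3\delta)$.
\end{lemma}

\begin{proof}
Otherwise each $b(g)$ has a lift $\tilde b(g)\in\Lambda_\R$ of norm less than $\lambda_1(\Lambda)/3$. The lattice vector $\tilde b(gh)-\tilde b(g)-g\tilde b(h)$ then has norm less than $\lambda_1(\Lambda)$, so it vanishes. Thus $\tilde b$ is a real cocycle of a finite group, hence a coboundary, and so is $b$.
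\end{proof}

\begin{prop}\label{prop:lower}
For every generating $k$-tuple $S$, we have $\diam(G,S)\ge D_k(G)/120$.
\end{prop}

\begin{proof}
Let $\Lambda$ have rank $r$. Put $r_0=\rk\Lambda^G$, $\rho=\rho(\Lambda)$, $h=|H^1(G,T_\Lambda)|$ and $\eps=40h^{-1/\rho}$. We must show that $\diam(G,S)\ge1/(3\eps)$, so we may assume $\eps\le1$.

Take the norm whose unit ball is the Voronoi cell of $\Lambda$ for an invariant inner product. This norm is invariant, $\lambda_1(\Lambda)\ge2$, and the unit ball maps onto $T_\Lambda$. Hence $T_\Lambda^k$, with the maximum metric, is covered by at most $(3/\eps)^{kr}$ balls of radius $\eps$.

Evaluation at $S$ embeds the group of cocycles in $T_\Lambda^k$. The coboundaries form the image of a linear subspace of $\Lambda_\R^k$ of dimension $r-r_0$, whose ball of radius $1/2$ embeds isometrically. Each cohomology class therefore contains at least $(4\eps)^{r_0-r}$ points at mutual distances greater than $2\eps$. Since $kr\le2\rho$ and $r\le\rho$, we have
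\[
h(4\eps)^{r_0-r}=40^\rho4^{r_0-r}\eps^{-kr}>(3/\eps)^{kr}.
\]
So two of these points lie in the same ball, and they belong to different classes. Apply Lemma \ref{lem:lift} to their difference, with $\delta=2\eps$.
\end{proof}

\subsection{Lattices attached to soluble groups}

From now until the end of Section \ref{sec:random}, $G$ is soluble and lattices carry invariant Euclidean norms. Call $\Lambda$ \emph{irreducible} if $\Lambda\otimes\Q$ is irreducible. In that case the orbit of a shortest vector spans $\Lambda_\R$. If $r$ is the rank, $\mu$ the covering radius and $\Lambda^*$ the dual lattice, this and Minkowski's theorem give
\begin{equation}\label{eq:round}
\mu(\Lambda)\le r\lambda_1(\Lambda),\qquad 1\le\lambda_1(\Lambda)\lambda_1(\Lambda^*)\le r.
\end{equation}

We now select a small family of irreducible lattices. Call an irreducible rational representation of a finite soluble group \emph{reduced} if every abelian normal subgroup of its image is cyclic. The next lemma is classical; compare \cite{Su}.

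\begin{lemma}\label{lem:reduced}
The image $H$ of a reduced representation of dimension $r$ has order at most $\exp(O(\log^2(2r)))$.
\end{lemma}

\begin{proof}
Let $Z$ be a maximal abelian normal subgroup of $H$. Its non-trivial subgroups are normal in $H$, so they fix no non-zero vector. Hence all the complex characters of $Z$ that occur are faithful. This gives $\varphi(|Z|)\le r$, and so $|Z|\le2r^2$.

Let $B$ be maximal among the normal subgroups with $Z\le B\le C_H(Z)$ and $B/Z$ abelian. Its centre is $Z$. An irreducible complex character of $B$ that is faithful on $Z$ vanishes outside $Z$, so it has degree $[B:Z]^{1/2}$. Thus $|B|\le2r^4$.

If $C_H(B)\ne Z$, then by solubility $C_H(B)$ contains a normal subgroup $B_1>Z$ of $H$ with $B_1/Z$ abelian. Maximality gives $BB_1=B$, so $B_1$ is central in $B$, a contradiction. Hence $|H|\le|Z||\Aut B|\le|B|^{1+\log_2|B|}$.
\end{proof}

Consider each subgroup $H\le G$ and each isomorphism class of reduced representations $W$ of $H$ for which $\Ind_H^GW$ is irreducible. Fix an $H$-lattice $M_0$ in $W$ and an invariant Euclidean norm with $\lambda_1(M_0)=1$. We call $M=\Ind_H^GM_0$, normed as an orthogonal sum, a \emph{standard lattice}. It is irreducible and $\lambda_1(M)=1$. These choices do not depend on $S$.

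\begin{lemma}\label{lem:standard}
There are at most $(2r)^{O(kr)}$ standard lattices of rank $r$. If $M$ is standard of rank at most $L$, then the image of $G$ in $\GL(M)$ has diameter at most $L^{O(\log L)}$ with respect to $S$.
\end{lemma}

\begin{proof}
Write $r=mr'$, where $m=[G:H]$. There are at most $m!^k$ choices for $H$, and each is generated by $km$ elements. The image of $H$ in $\GL(W)$ has order at most $N=\exp(O(\log^2(2r')))$. By counting power-commutator presentations, there are at most $N^{O(\log^2N)}$ soluble groups of order at most $N$. Each receives at most $N^{km}$ homomorphisms from $H$ and has at most $N$ irreducible representations. This proves the first claim.

The permutation group induced on $G/H$ embeds in an iterated wreath product of primitive soluble groups whose degrees multiply to $m$. A primitive soluble group of degree $d$ is affine, so its order is at most $d^{1+\log_2d}$. The image $\bar G$ of $G$ in $\GL(M)$ therefore has exponent $e\le Nm^{1+\log_2m}\le L^{O(\log L)}$.

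It remains to apply the bound $\diam(\bar G,S)\le eL^{O(1)}$ of \cite{EMST}. We include a short proof, based on an idea of Milnor \cite{Mi}. Suppose that the $j$-th derived subgroup is generated by elements of length at most $\ell_j$. Their commutators normally generate the next one. The conjugates of these commutators by words of length at most $i$ generate a subgroup, which grows strictly with $i$ until it is normal. Hence $\ell_{j+1}\le4\ell_j+2L$. The derived length is $O(\log L)$ by \cite{Gl}, so $\ell_j\le L^{O(1)}$. Each abelian layer is generated by at most $L$ of these elements, so it is covered by words of length at most $eL\ell_j$. Now sum over the layers.
\end{proof}

The next lemma shows that little is lost by using only standard lattices.

\begin{lemma}\label{lem:clifford}
Let $v\ne0$ generate a $\Q[G]$-module of dimension at most $L$, whose real span carries an invariant norm, not necessarily Euclidean. There are a standard lattice $M$ and an injective $G$-homomorphism $\Psi\colon M\to\Z[G]v$ such that
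\[
\|\Psi(u)\|\le L^{O(\log L)}\|u\|\,\|v\|\qquad(u\in M).
\]
\end{lemma}

\begin{proof}
We repeatedly modify a pair $(H,v')$, starting from $(G,v)$. Put $V=\Q[H]v'$, and let $\bar H$ be the image of $H$ in $\GL(V)$. Suppose that $\bar H$ has an elementary abelian normal $p$-subgroup $B$ for which $V$ is not isotypic over $\Q$. Note that $p\le L+1$.

Distinct $B$-isotypic components have distinct kernels. So if $v'$ has non-zero projection on at least two components, some $g\in B$ is trivial on some but not all of those components. Multiplication by $1-g$ kills exactly the projections on which $g$ is trivial, and multiplication by $1+g+\dots+g^{p-1}$ kills exactly the others. One of these operations at least halves the total dimension of the components supporting $v'$. It leaves $v'$ non-zero and multiplies its norm by at most $p$. Repeat until $v'$ lies in a single component, and then replace $H$ by the stabiliser of that component.

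The new module $V$ lies in that component. Hence the process stops, and it uses at most $\log_2L$ multiplications in all. At the end, $\|v'\|\le L^{O(\log L)}\|v\|$. Moreover, every non-trivial elementary abelian normal subgroup of $\bar H$ is cyclic and fixes no non-zero vector. It follows that any irreducible constituent $W$ of $V$ is a faithful reduced representation of $\bar H$. By the Clifford correspondence, applied at each change of $H$, the representation $\Ind_H^GW$ is irreducible.

Let $M_0$ be the lattice chosen in $W$. For $u^*\in M_0^*$, the formula
\[
\Psi_0(u)=\sum_{h\in\bar H}\langle h^{-1}u,u^*\rangle\,hv'
\]
defines an $H$-homomorphism $M_0\to\Z[G]v$. As $u$ and $u^*$ vary, the span of the elements $\sum_h\langle h^{-1}u,u^*\rangle h$ contains the central idempotent of $W$, which does not kill $v'$. The shortest vectors of $M_0^*$ span it rationally, so $\Psi_0\ne0$ for one of them, and $\|u^*\|\le L$ by \eqref{eq:round}. By Lemma \ref{lem:reduced}, $\Psi_0$ has operator norm at most $L^{O(\log L)}\|v\|$. Its extension $\Psi$ to $M=\Ind_H^GM_0$ has operator norm at most $\sqrt L$ times larger. It is injective because $M$ is irreducible.
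\end{proof}

\subsection{Constructing the torus}

\begin{prop}\label{prop:main}
There is an absolute constant $C$ such that the following holds with $E=L^{C\log L}$. If $\gamma=\diam(G,S)>2E$, then there are a lattice $\Lambda$ dual to a standard lattice of rank at most $L$, a cocycle $b\colon G\to T_\Lambda$, and an element $a\in G$ acting trivially on $\Lambda$, such that
\[
\max_i\|b(s_i)\|\le E/\gamma\qquad\text{and}\qquad 0<\|b(a)\|\le E/\gamma .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a jump in the diameter.} Let $G=G_0>\dots>G_h=1$ be the derived series. Put $\Delta_j=\max(1,\diam(G/G_j,S))$ and $K=100L^3$. Since $h=O(\log L)$, we may assume that $\gamma>K^h$. Take the largest $j$ with $\Delta_{j+1}\ge K\Delta_j$, and write
\[
A=G_j/G_{j+1},\qquad\Delta=\Delta_j,\qquad\gamma'=\Delta_{j+1}.
\]
Then $\gamma'\ge K\Delta$ and $\gamma'\ge K^{-h}\gamma$.

\emph{Step 2: a small character.} Let $X$ be the set of elements of $A$ of length at most $4\Delta$ in $G/G_{j+1}$. It generates $A$ by Schreier's lemma. If $m$ is the diameter of $A$ with respect to $X$, then $\gamma'\le\Delta+4\Delta m$, so $m\ge\gamma'/(5\Delta)$.

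Choose a maximal subset $\{x_1,\dots,x_t\}$ of $X$ with distinct subset sums. Then $t\le L$, and every element of $X$ is a combination of the $x_i$ with coefficients in $\{0,\pm1\}$. The kernel of the resulting surjection $\Z^t\to A$ has Euclidean covering radius at least $m/\sqrt t$. By the transference theorem \cite{Ban}, the covering radius of a lattice in $\R^t$ times the minimum of its dual is at most $t$. So the dual of this kernel contains a non-zero vector of $\ell^1$ norm at most
\[
\eta:=\frac{5L^2\Delta}{\gamma'}\le\frac1{20L}.
\]
That vector defines a non-trivial character $\chi\colon A\to\R/\Z$ whose values on $X$ are within $\eta$ of $0$.

\emph{Step 3: a real lift.} Let $R$ be the kernel of $F\to G/G_j$, and let $\sigma$ be a Schreier transversal made of shortest words. The associated free basis of $R$ consists of words of length at most $3\Delta$. Define a homomorphism $\phi\colon R\to\Q$ by sending each basis element to the lift in $[-\eta,\eta]$ of its image under $\chi$. Then $\phi$ reduces to $\chi$ modulo $\Z$.

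Let $w\in R$ with $|w|\le3\Delta$, and let $w_i$ be its prefixes. The elements $w_i\sigma(w_i)^{-1}$ have length at most $4\Delta$, so their images under $\phi$ lie within $\eta$ of $\Z$. These images start at $0$ and change by at most $\eta$ at each step. Hence $|\phi(w)|\le\eta$. An arbitrary $w\in R$ is a product of $\lceil|w|/\Delta\rceil$ elements of $R$ of length at most $3\Delta$. Applying this to high powers of $w$ gives $|\phi(w)|\le\eta|w|/\Delta$.

The group $G$ acts on $\Hom(R,\R)$ by conjugation. The norm
\[
\|\psi\|=\sup_{1\ne w\in R}|\psi(w)|/|w|
\]
is invariant, as one sees by taking powers again. We have shown that
\begin{equation}\label{eq:phi}
0<\|\phi\|\le\eta/\Delta=5L^2/\gamma'.
\end{equation}

We claim that $\dim\Q[G]\phi\le\log_2|G|$. If not, take $\lfloor\log_2|G|\rfloor+1$ linearly independent conjugates of $\phi$. Two of their subset sums reduce to the same character of $A$. The difference of these sums is non-zero, integer-valued and of norm at most $L\eta/\Delta$. Its values on the basis of $R$ are then integers of absolute value at most $3L\eta<1$, a contradiction.

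\emph{Step 4: a cocycle.} Lemma \ref{lem:clifford} and \eqref{eq:phi} give a standard lattice $M$ of rank $r\le L$ and an injective $G$-homomorphism $\Psi\colon M\to\Z[G]\phi$ of operator norm $\delta\le L^{O(\log L)}/\gamma$. In particular $R$ acts trivially on $M$. Put $\Lambda=M^*$, and define a non-zero homomorphism $\beta\colon R\to\Lambda_\R$ by $\langle\beta(w),u\rangle=\Psi(u)(w)$. It satisfies $\beta(gwg^{-1})=g\beta(w)$, and it maps the kernel of $F\to G$ into $\Lambda$.

Let $u_1,\dots,u_r$ be an orthonormal basis of $M_\R$. Define $f\colon F\to\Lambda_\R$ by McShane's extension formula
\[
\langle f(w),u_i\rangle=\inf_{x\in R}\bigl(\langle\beta(x),u_i\rangle+\delta|x^{-1}w|\bigr).
\]
The infimum is at least $-\delta|w|$, so it is finite. The map $f$ is $\sqrt r\delta$-Lipschitz, and $f(xw)=\beta(x)+f(w)$ for $x\in R$. We may therefore set
\[
\tilde b(w)=\frac1{[F:R]}\sum_{g\in R\backslash F}g^{-1}\bigl(f(gw)-f(g)\bigr).
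\]
This is a cocycle $F\to\Lambda_\R$. It extends $\beta$ and satisfies $\|\tilde b(w)\|\le\sqrt r\delta|w|$. Modulo $\Lambda$ it vanishes on the kernel of $F\to G$, so it descends to a cocycle $b\colon G\to T_\Lambda$.

Finally, let $R_0\supseteq R$ be the kernel of $F\to\GL(\Lambda)$. By Lemma \ref{lem:standard} and Schreier's lemma, $R_0$ is generated by words of length at most $L^{O(\log L)}$. The restriction of $\tilde b$ to $R_0$ is a non-zero homomorphism. So if $C$ is large enough, one of these words $w$ satisfies $0<\|\tilde b(w)\|\le E/\gamma<1/2$. Since $\lambda_1(\Lambda)\ge1$ by \eqref{eq:round}, we can take $a$ to be the image of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
In the action given by Proposition \ref{prop:main}, the element $a$ is a non-zero translation, so there is no global fixed point. The generators move $0$ by at most $E/\gamma$. The converse is Lemma \ref{lem:lift}, with the given point taken as origin.
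\end{proof}

\section{Random generators of soluble groups}\label{sec:random}

We use Gasch\"utz's lemma \cite{Ga55}: if a finite group can be generated by $k$ elements, then all generating $k$-tuples of a given quotient have the same positive number of generating lifts. In particular, a random generating tuple projects to a random generating tuple. The next lemma follows Gasch\"utz's method for counting generating tuples \cite{Ga59}.

\begin{lemma}\label{lem:gen}
Let $\bar G$ be a quotient of $G$, and let $V$ be an abelian normal subgroup of $\bar G$ that is generated, as a group, by $r$ elements. Among the lifts to $\bar G$ of a generating $k$-tuple of $\bar G/V$, a proportion at least $L^{-r}$ generate $\bar G$.
\end{lemma}

\begin{proof}
The Frattini subgroup of $V$ lies in that of $\bar G$, so we may factor it out. Then $V$ has at most $r$ chief factors for each prime $p$, and we lift through them one at a time.

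Consider a minimal normal abelian $p$-subgroup $U$. The lifts that fail to generate are in bijection with the complements of $U$, so their number is $0$ or a power of $p$. This number is less than $|U|^k$ by Gasch\"utz's lemma, so the proportion of failures is at most $1/p$. To conclude, note that $|G|$ has at most $L-1$ prime divisors, whence $\prod_{p\mid\,|G|}(1-1/p)\ge1/L$.
\end{proof}

\begin{lemma}\label{lem:smallball}
Let $\Lambda$ be dual to a standard lattice of rank $r\le L$, let $b\colon G\to T_\Lambda$ be a cocycle, and let $0<\eps<1$. Suppose that $0<\|b(a)\|\le\eps$ for some $a$ acting trivially on $\Lambda$. For a random generating $k$-tuple $S$, the probability that some cocycle cohomologous to $b$ has norm at most $\eps$ on all of $S$ is at most $(L^{O(1)}\eps)^{\rho(\Lambda)}$.
\end{lemma}

\begin{proof}
Let $\bar G$ be the group of affine maps of $T_\Lambda$ given by $b$, and let $V\subset T_\Lambda$ be its subgroup of translations. The event depends only on the image of $S$ in $\bar G$. The preimage of $V$ in $\Lambda_\R$ is an irreducible lattice containing a non-zero vector of norm at most $\eps$. By \eqref{eq:round}, its covering radius is at most $r\eps$. Since $\lambda_1(\Lambda)\ge1$, a comparison of volumes shows that a ball of radius $3\eps$ in $T_\Lambda$ contains a proportion at most $(2(r+3)\eps)^r$ of any coset of $V$.

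Fix the image of $S$ in $\bar G/V$, and first choose the lifts to $\bar G$ independently and uniformly. The $b(s_i)$ are then independent and uniform on cosets of $V$. The event is that, for some $x\in T_\Lambda$,
\[
\|b(s_i)+s_ix-x\|\le\eps\qquad(1\le i\le k).
\]
By \eqref{eq:round}, $T_\Lambda$ has an $\eps$-net with at most $(3r^2/\eps)^r$ points. We may restrict $x$ to this net if we replace $\eps$ by $3\eps$ in the display. The probability is thus at most
\[
(3r^2/\eps)^r\,(2(r+3)\eps)^{kr}.
\]
If $\Lambda$ is the trivial lattice, then $x$ plays no role and the first factor can be dropped. Otherwise $\Lambda^G=0$. In both cases we obtain the bound $(L^{O(1)}\eps)^{\rho(\Lambda)}$. By Lemma \ref{lem:gen}, conditioning the lifts to generate multiplies it by at most $L^r\le L^{\rho(\Lambda)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soluble}]
The lower bound is Proposition \ref{prop:lower}. Let $0<\eps<1/2$, and let $E$ be as in Proposition \ref{prop:main}. If $\diam(G,S)\ge E/\eps$, then the event of Lemma \ref{lem:smallball} occurs for some $\Lambda$ and some cohomology class satisfying its hypothesis. That hypothesis depends only on the class, and not on $S$.

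By \eqref{eq:D}, there are at most $D_k(G)^{\rho(\Lambda)}$ classes for each $\Lambda$. Lemma \ref{lem:standard} bounds the number of lattices. So, for an absolute constant $C_1\ge1$ and $\eps\le L^{-C_1}/D_k(G)$,
\[
\mathbb P\bigl(\diam(G,S)\ge E/\eps\bigr)\le\sum_{r\ge1}\bigl(L^{C_1}\eps D_k(G)\bigr)^{(k-1)r}.
\]
The choice $\eps=L^{-C_1-2}/D_k(G)$ makes this at most $1/L$.
\end{proof}

\section{Arbitrary finite groups and limiting distributions}\label{sec:limit}

We first describe the limiting spaces. Let $\sigma$ be a generating $k$-tuple of a finite group $P$. Let $M=M_\sigma$ be the \emph{relation module}, that is, the abelianisation of the kernel of $F\to P$. It is also the group of integral cycles of the Cayley multigraph of $(P,\sigma)$, which has $k|P|$ edges. We give $M_\R$ the $\ell^1$ norm on edges. By \cite{Ga54},
\begin{equation}\label{eq:relation}
M\otimes\Q\simeq\Q\oplus\Q[P]^{k-1}.
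\end{equation}

For an irreducible rational representation $W$ of $P$, let $V_W\subset M_\R$ be the real span of the $W$-isotypic component, and let $m_W$ be the multiplicity of $W$. Let $\mathsf H_W$ be the group of elements of reduced norm one in $\End_P(V_W)$. Thus $\mathsf H_W\simeq\SL_{m_W}(\mathcal D_W\otimes\R)$ for a division algebra $\mathcal D_W$ over $\Q$. We let $\mathsf H_W$ act trivially on the other components. These groups also appear in the work of Grunewald and Lubotzky \cite{GL} on $\Aut(F)$.

\begin{thm}\label{thm:limit}
Let $k$, $G_n$ and $S$ be as in Theorem \ref{thm:all}.

\emph{(i)} If $D_k(G_n)=|G_n|^{o(1)}$, then $\diam(G_n,S)=|G_n|^{o(1)}$, uniformly in $S$.

\emph{(ii)} Suppose that $D_k(G_n)\ge|G_n|^\eps$ for a fixed $\eps>0$. Along a subsequence, the metric spaces $D_k(G_n)^{-1}\Gamma(G_n,S)$ converge in distribution, for the Gromov--Hausdorff topology, to a random torus $V/zh\Lambda'$ of the following form. There are a finite group $P$ and a non-empty set $\mathcal W$ of irreducible rational representations of $P$. Choose a random generating $k$-tuple $\sigma$ of $P$. Given $\sigma$:
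\begin{itemize}
\item $V=\bigoplus_{W\in\mathcal W}V_W$, with its norm as a quotient of $M_\R$;
\item $\Lambda'$ takes finitely many values among the $P$-invariant lattices of $V$, and $z$ takes values in a compact subset of the centre of $\Aut_P(V)$;
\item $h$ is independent of $(z,\Lambda')$ and is Haar distributed on $\prod_{W\in\mathcal W}\mathsf H_W/\Gamma_W$, where $m_W\ge2$ and $\Gamma_W$ is an arithmetic subgroup preserving every value of $\Lambda'$.
\end{itemize}
\end{thm}

Theorem \ref{thm:all} follows, since every sequence has a subsequence to which (i) or (ii) applies. The proof uses two results from the literature.

The first is due to Breuillard and Tointon \cite[Theorem 4.1]{BT}; see also \cite[Section 2]{EP} for the passage from nilpotent to abelian quotients. For every $\eps>0$ there is an integer $i$ with the following property. If $k$ is fixed, $|G|$ is large and $\gamma=\diam(G,S)\ge|G|^\eps$, then the ball of radius $\gamma^{3/4}$ contains a normal subgroup $H$ such that $G/H$ has an abelian subgroup of index at most $i$.

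The second is the equidistribution of Hecke points, in the form proved by Eskin and Oh \cite{EO}. Let $\mathsf H$ be a connected non-compact almost $\Q$-simple real algebraic group, and let $\Gamma\subset\mathsf H(\Q)$ be an arithmetic subgroup. Suppose that $h_n\in\mathsf H$ commensurates $\Gamma$ and that its \emph{degree} $|\Gamma h_n\Gamma/\Gamma|$ tends to infinity. Then the finite sets $\Gamma h_n\Gamma/\Gamma$ equidistribute in $\mathsf H/\Gamma$.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We write $G=G_n$ and pass to subsequences freely. Implied constants are independent of $n$ and $S$.

\emph{Step 1: reduction to lattices.} Suppose that $\gamma=\diam(G,S)\ge|G|^{\eps/2}$. Let $N$ be the intersection of all subgroups of index at most $i$, where $i$ is given by the first result above. This subgroup does not depend on $S$. It has bounded index, and $[N,N]$ lies in the ball of radius $\gamma^{3/4}$. Put $A=N^\ab$, $P=G/N$ and $\tilde G=G/[N,N]$. Then $\Gamma(G,S)$ is within $o(\gamma)$ of $\Gamma(\tilde G,S)$, and in particular $|A|\gg\gamma$. The lattice $\Z[P]$ now shows that $D_k(G)$ is at least a fixed positive power of $|G|$. This proves (i).

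In case (ii), the reduction applies to every $S$, by Proposition \ref{prop:lower}. We may assume that $P$ is fixed. The image $\sigma$ of $S$ is a random generating tuple of $P$, and we condition on it. The map $F\to\tilde G$ induces a surjective $P$-homomorphism $\psi\colon M\to A$. Let $\Lambda_S$ be its kernel.

A cycle $c\in M$ is represented by a closed walk of length at most $\|c\|_1+2k|P|$: add every edge in both directions and take an Euler circuit. No walk of length less than $\|c\|_1$ represents it. Hence $\Gamma(\tilde G,S)$ is within $O(1)$ of the torus $M_\R/\Lambda_S$.

\emph{Step 2: invariance.} A surjective $P$-homomorphism $\psi\colon M\to A$ arises in this way if and only if it maps the class in $H^2(P,M)$ defined by $F$ to the class of $\tilde G$ in $H^2(P,A)$. It then arises from exactly $|Z^1(P,A)|$ generating tuples of $\tilde G$ above $\sigma$. Since $|P|$ kills $H^2(P,M)$, the law of $\Lambda_S$ is invariant under every $u\in\Aut_P(M)$ with $u\equiv1$ modulo $|P|$.

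By the Jordan--Zassenhaus theorem, we can write $\Lambda_S=a\Lambda_1$. Here $\Lambda_1$ belongs to a fixed finite set of $P$-lattices in $M\otimes\Q$, and $a=(a_W)_W\in\Aut_P(M\otimes\Q)$. After enlarging the finite set, we may assume that the reduced norm of each $a_W$ is positive at every real place of the centre $K_W$ of $\mathcal D_W$. Choose arithmetic subgroups $\Gamma_W\subset\mathsf H_W$ that preserve $M$ and every $\Lambda_1$, and that act trivially on $M/|P|M$. The law of $\Lambda_S$ is invariant under $\prod_W\Gamma_W$.

\emph{Step 3: the scale.} For each $W$, fix a $P$-lattice $\Lambda_W\subset W$ that is stable under the ring of integers $\mathcal O_W$ of $K_W$. Put
\[
T_W=T_{\Lambda_W},\qquad\delta_W=|\Hom_P(A,T_W)|^{1/\rho(\Lambda_W)},\qquad\delta=\max_W\delta_W.
\]
These numbers do not depend on $S$. The inflation--restriction sequence gives $|\Hom_P(A,T_W)|\asymp|H^1(G,T_W)|$, so $\delta\ll D_k(G)$.

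By \eqref{eq:relation}, the space $U=\Hom_P(M\otimes\Q,W)$ has dimension $\rho(\Lambda_W)$. It contains the lattices
\[
Y=\Hom_P(M,\Lambda_W)\subset Y_S=\Hom_P(\Lambda_S,\Lambda_W).
\]
The quotient $Y_S/Y$ is the intersection of $\Hom_P(A,T_W)$ with the identity component of $\Hom_P(M,T_W)$. Thus $|Y_S/Y|\asymp\delta_W^{\dim U}$. This index is also comparable to the absolute determinant of $a_W$ acting on $U$. For an element of a simple $\Q$-algebra, the quantity $|\det|^{1/\dim}$ is the same on all non-zero modules, left or right. Therefore
\begin{equation}\label{eq:det}
|\det(a_W|V_W)|^{1/\dim V_W}\asymp\delta_W .
\end{equation}

We may assume that each $\delta_W$ is bounded or tends to infinity, and that each $\delta_W/\delta$ converges. Note that $\delta\to\infty$, since $|\det a|\asymp|A|$. If $\delta_W$ is bounded, then $\Lambda_S\cap V_W$ has bounded index in $M\cap V_W$, and hence bounded covering radius.

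\emph{Step 4: the degrees.} Suppose that $\delta_W\to\infty$. As $G$ has a generating $(k-1)$-tuple, $A$ is a quotient of the relation module $M'$ of a generating $(k-1)$-tuple of $P$. We may take $M'$ to be fixed. Then
\begin{equation}\label{eq:embed}
Y_S/Y\subset\Hom_P(A,T_W)\subset\Hom_P(M',T_W).
\end{equation}
Let $t$ and $t'$ be the dimensions over $K_W$ of $U$ and of $\Hom_P(M'\otimes\Q,W)$. We have $t'<t$ by \eqref{eq:relation}, and $t'>0$ by \eqref{eq:embed}. In particular $m_W\ge2$.

We claim that the degree of $a_W$ with respect to $\Gamma_W$ tends to infinity, uniformly in $S$. If not, then along a subsequence some $\Lambda_S$ is preserved by a fixed subgroup $\Gamma'$ of finite index in $\Gamma_W$. As $m_W\ge2$, the group $\Gamma'$ is Zariski dense in $\mathsf H_W$. Together with $\End_P(\Lambda_W)$, it therefore generates an order in $\End_{K_W}(U)$. This order preserves $Y_S$, and it contains $e\End_{\mathcal O_W}(Y)$ for a fixed integer $e\ge1$.

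The lattice $\End_{\mathcal O_W}(Y)Y_S$ equals $\mathfrak a^{-1}Y$ for an ideal $\mathfrak a\subset\mathcal O_W$. Hence
\[
e\mathfrak a^{-1}Y\subset Y_S\subset\mathfrak a^{-1}Y.
\]
So $Y_S/Y$ is killed by $\mathfrak a$ and has order comparable to $|\mathcal O_W/\mathfrak a|^t$. On the other hand, the $\mathfrak a$-torsion of $\Hom_P(M',T_W)$ has order $O(|\mathcal O_W/\mathfrak a|^{t'})$. Since $|Y_S/Y|\to\infty$, this contradicts \eqref{eq:embed} and proves the claim.

\emph{Step 5: the limit.} Let $\delta_W\to\infty$. The units of $\mathcal O_W$ that preserve $\Lambda_1$, acting on $V_W$ alone, form a subgroup of finite index. We may multiply $a_W$ by such a unit. By Dirichlet's unit theorem and \eqref{eq:det}, we can then write
\[
a_W=\delta_Wz_Wh_W,
\]
where $h_W\in\mathsf H_W$ and $z_W$ lies in a fixed compact subset of $(K_W\otimes\R)^\times$. The element $h_W$ commensurates $\Gamma_W$ and has the same degree as $a_W$.

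By Step 2, the law of $\Lambda_S$ is unchanged if we replace each $h_W\Gamma_W$, independently, by a uniform point of $\Gamma_Wh_W\Gamma_W/\Gamma_W$. By Step 4 and \cite{EO}, these points converge jointly to independent Haar distributed points, uniformly in $(a,\Lambda_1)$. It follows that, for every $W$, the covering radius of $\Lambda_S\cap V_W$ is $O(\delta_W)$ in probability.

Let $\mathcal W$ be the set of $W$ with $\lim\delta_W/\delta>0$, and let $\pi\colon M_\R\to V$ be the projection. The fibres of $M_\R/\Lambda_S\to V/\pi(\Lambda_S)$ have diameter $o(\delta)$ in probability. Moreover,
\[
\delta^{-1}\pi(\Lambda_S)=\Bigl(\frac{\delta_W}{\delta}z_Wh_W\Bigr)_{W\in\mathcal W}\pi(\Lambda_1).
\]
Along a subsequence, the joint law of $\Lambda_1$ and the $z_W$ converges for each of the finitely many $\sigma$. Thus $\delta^{-1}\Gamma(G,S)$ converges to a torus of the stated form. Proposition \ref{prop:lower} now gives $D_k(G)\ll\delta$. So we may assume that $\delta/D_k(G)$ converges to a positive number, which we absorb in $z$.
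\end{proof}

Suppose that the $G_n$ are nilpotent of bounded class. A fixed power of the augmentation ideal of $\Z[P]$ then kills $A$, so $\delta_W$ is bounded for every non-trivial $W$. In this case $V$ is $\R^k$ with the $\ell^1$ norm and $\pi(\Lambda_S)$ has covolume $|G_n^\ab|$, and we recover the law of \cite{EP}.

In general, \eqref{eq:det} gives $\delta_W^{\dim V_W}\ll|A|$, and $\dim V_W\ge k-1$. Hence, for every sequence as in Theorem \ref{thm:all}, we have $\diam(G_n,S)=O(|G_n|^{1/(k-1)})$ in probability. For $k\ge3$, dihedral groups attain this order.

\section{Concluding remarks}

The factor $L^{C\log L}$ in Theorem \ref{thm:soluble} has two sources: the choice of a layer in Proposition \ref{prop:main}, and the passage to standard lattices. We do not know whether it is needed.

\textbf{Question:} Can $L^{C\log L}$ be replaced by $L^C$ in Theorems \ref{thm:soluble} and \ref{thm:torus}?

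For groups that are not soluble and have $D_k(G)=|G|^{o(1)}$, we have only shown that the diameter is $|G|^{o(1)}$.

\textbf{Question:} Does Theorem \ref{thm:soluble} hold for all finite groups, assuming Babai's conjecture?

Finally, when $D_k(G)$ is subpolynomial but much larger than $L^{C\log L}$, the dimension of the relevant tori can tend to infinity.

\textbf{Question:} In that case, is the diameter concentrated within a factor $1+o(1)$ of its median?

\end{document}
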